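\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{mathtools,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\g}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cn}{\check{\mathfrak n}}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\ii}{\mathrm i}
\newcommand{\cP}{\mathcal P}

\title[Exponential non-arithmeticity]{Exponential non-arithmeticity of Jordan spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Jordan spectrum of a Zariski dense subsemigroup of a semisimple real algebraic group is exponentially dense inside its limit cone: every large vector $v$ in a closed interior subcone is within $e^{-c\|v\|}$ of a Jordan projection. In the absence of compact factors, the holonomy can be prescribed to the same accuracy. The rate is optimal up to the value of $c$. The main step is a spectral gap for Zariski dense random walks that is uniform over the unitary principal series. It removes the splitness hypothesis from a theorem of J.~Li and includes holonomy. We also obtain a local limit theorem for Jordan projections in exponentially small windows.
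\end{abstract}

\maketitle

\section{Introduction}

The lengths of the closed geodesics of a non-elementary hyperbolic manifold generate a dense subgroup of $\R$. Benoist \cite{Be1,Be2} proved the analogous statement in every rank, and Oh--Sarkar \cite{OS} recently gave a dynamical proof of his theorem. These results concern the group generated by the spectrum and carry no rate. In this paper we show that the spectrum itself becomes dense at an exponential rate.

Let $G$ be the group of real points of a connected semisimple real algebraic group, or its identity component. We assume that $G$ has no compact factors. For statements about Jordan projections alone this is no restriction, since one may divide by the compact factors. Let $P=MAN$ be a minimal parabolic subgroup, $\fa^+\subset\fa=\operatorname{Lie}(A)$ the positive Weyl chamber, and $\lambda:G\to\fa^+$ the Jordan projection. An element $g$ is \emph{loxodromic} if $\lambda(g)\in\intr\fa^+$. It is then conjugate to an element
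\[
\hat\lambda(g)=m(g)\exp\lambda(g)\in MA,
\]
where the \emph{holonomy} $m(g)\in M$ is unique up to conjugacy.

Let $\Gamma\subset G$ be a Zariski dense subsemigroup. Its limit cone $\mathcal L_\Gamma$ is the closed cone spanned by $\lambda(\Gamma)$. Benoist showed that $\mathcal L_\Gamma$ is convex with nonempty interior and that $\lambda(\Gamma)$ generates a dense subgroup of $\fa$. Let $M_\Gamma<M$ be generated by the identity component $M^\circ$ and the holonomies of the loxodromic elements of $\Gamma$.

\begin{theorem}\label{t:dense}
Let $\Gamma\subset G$ be a Zariski dense subsemigroup and let $\mathcal C\subset\intr\mathcal L_\Gamma\cup\{0\}$ be a closed cone. There is $c>0$ such that, for every sufficiently large $v\in\mathcal C$ and every $m\in M_\Gamma$, some loxodromic $\gamma\in\Gamma$ satisfies
\[
\|\lambda(\gamma)-v\|\le e^{-c\|v\|}\qquad\text{and}\qquad d(m(\gamma),m)\le e^{-c\|v\|}
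\]
for a suitable representative $m(\gamma)$ of its holonomy.
\end{theorem}

The group $M_\Gamma$ cannot be enlarged, and the rate is optimal up to the value of $c$. Indeed, a Schottky semigroup has $O(e^{hT})$ Jordan projections of norm at most $T$ for some $h$, which forces $c\le h/\dim\fa$. Since $h$ can be arbitrarily small, $c$ must depend on $\Gamma$.

We deduce Theorem \ref{t:dense} from a spectral form of non-arithmeticity. Put $\|g\|=\|\Ad g\|$. Call a Borel probability measure $\mu$ on $G$ \emph{admissible} if its support generates a Zariski dense subsemigroup and $\int\|g\|^s\,d\mu(g)<\infty$ for some $s>0$. For an irreducible unitary representation $(\rho,H)$ of $MA$, let $|\rho|$ be the norm of the linear map $d\rho$. Let $C^\omega(\rho)$ be the space of functions $f:G\to H$ which satisfy
\[
f(g\zeta n)=\rho(\zeta)^{-1}f(g)\qquad(\zeta\in MA,\ n\in N)
\]
and are $\omega$-H\"older on the maximal compact subgroup $K$. Its norm is $\|f\|_\infty+[f]$, where $[f]$ is the H\"older constant on $K$. Define
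\[
\cP_\rho f(x)=\int_G f(gx)\,d\mu(g).
\]

\begin{theorem}\label{t:gap}
Let $\mu$ be admissible and let $\omega>0$ be sufficiently small. For every $\varepsilon>0$ there are $C,c>0$ such that
\[
\|\cP_\rho^n\|_{C^\omega(\rho)}\le C(1+|\rho|)\,e^{-cn}
\]
for all $n\ge1$ and all irreducible unitary representations $\rho$ of $MA$ with $|\rho|\ge\varepsilon$.
\end{theorem}

A second consequence describes the Jordan projections of random products. Let $S_n=g_n\cdots g_1$, where the $g_j$ are independent with law $\mu$. Let $\lambda_\mu$ be the Lyapunov vector, $p_\mu$ the density of the Gaussian limit of $(\lambda(S_n)-n\lambda_\mu)/\sqrt n$, and $r=\dim\fa$.

\begin{theorem}\label{t:llt}
Let $\mu$ be admissible.
\begin{enumerate}
\item For every $\varepsilon>0$ there are $C,c>0$ such that, whenever $|\rho|\ge\varepsilon$,
\[
\bigl|\E\bigl[\operatorname{tr}\rho(\hat\lambda(S_n))\,;\,S_n\text{ loxodromic}\bigr]\bigr|\le C\dim\rho\,(1+|\rho|)^2e^{-cn}.
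\]
\item There is $c>0$ such that for every $\varphi\in C_c^\infty(\fa)$, as $n\to\infty$,
\[
\frac{n^{r/2}}{\delta^r}\,\E\,\varphi\Bigl(\frac{\lambda(S_n)-v}{\delta}\Bigr)=p_\mu\Bigl(\frac{v-n\lambda_\mu}{\sqrt n}\Bigr)\int_\fa\varphi+o(1)
\]
uniformly in $v\in\fa$ and $\delta\in[e^{-cn},1]$.
\end{enumerate}
\end{theorem}

Qualitative refinements of Benoist's theorem are due to Quint \cite{Qu} and, with holonomy, to Guivarc'h--Raugi \cite{GR} and Grama--Quint--Xiao \cite{GQX1}. The last of these leads to a local limit theorem for the operator norm \cite{GQX2}. For convex cocompact groups in rank one, estimates of exponential strength were obtained by Dolgopyat's method \cite{Do}; see Naud \cite{Na}, Stoyanov \cite{St}, and Sarkar--Winter \cite{SW}, who also treat holonomy. For Anosov subgroups, Chow--Sarkar \cite{CS} count the values of a positive linear form on $\lambda(\Gamma)$ with a power saving, and Chow--Oh \cite{CO} count Jordan projections with holonomy in tubes of fixed width.

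The closest earlier result is due to Li \cite[Theorem 1.4]{Li}, who proved the uniform spectral gap when $G$ is \emph{split} and $\rho$ is a character of $A$. He also announced work with Sert on shrinking targets in that setting. For split groups $M$ is finite and the root spaces are lines, and his proof rests on the discretized sum-product theorem in $\R^r$. Theorem \ref{t:gap} also covers groups such as $\mathrm{SL}_n(\mathbb C)$, $\mathrm{SO}(p,q)$ and $\mathrm{SU}(p,q)$, and it is uniform in the representation of $M$. Our proof uses no sum-product estimate. We do not treat holonomy in compact factors, where Theorem \ref{t:gap} would contain the open spectral gap problem for dense subgroups of compact Lie groups.

Our starting point is the observation of Oh--Sarkar that non-arithmeticity comes from a rectangular holonomy whose derivative is a Lie bracket of opposite root vectors. We cut a random word into three blocks and freeze the middle one. For a suitable length of the middle block, the outer blocks interact only through this bracket. Coherent states, in the sense of Berezin \cite{Ber}, then replace $\rho$ by a family of characters. What remains is a scalar bilinear oscillatory integral, which we bound by showing that the law of one variable has Fourier decay outside a sparse set of frequencies.

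Estimates of this last kind go back to Kaufman's use of the Erd\H os--Kahane argument \cite{Ka}. Khalil \cite{Kh} proved a general one and used it for exponential mixing in rank one; see also \cite{BKS}. His theorem assumes affine non-concentration in Euclidean balls, which is not available here because different simple roots contract at different rates. We combine the Erd\H os--Kahane count with a martingale version of Dolgopyat's cancellation, in the spirit of Dyatlov--Jin \cite{DJ}.

\section{Preliminaries}

The letters $C,c$ denote positive constants which may change from line to line. They may depend on $G$, $\mu$, $\omega$ and explicitly fixed parameters, but never on $\rho$, $n$ or a base point.

\subsection{Structure theory}
Write $Z=MA$, let $\check N$ be opposite to $N$, and decompose $\g=\cn\oplus\fz\oplus\fn$ accordingly. We use the inner product on $\g$ given by the Cartan involution. On $K$ we use the bi-invariant distance coming from a faithful orthogonal representation, and on $Z=M\times A$ the sum of the distances on $M$ and $\fa$. Thus $\rho$ is $C(1+|\rho|)$-Lipschitz. The finite group $M/M^\circ$ is abelian. The Cartan projection $\kappa$ and the Iwasawa cocycle $\sigma$ are defined by $g\in Ke^{\kappa(g)}K$ with $\kappa(g)\in\fa^+$, and $gk\in Ke^{\sigma(g,k)}N$.

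Let $\Pi$ be the set of simple roots and put
\[
V=\bigoplus_{\alpha\in\Pi}\g_\alpha,\qquad \check V=\bigoplus_{\alpha\in\Pi}\g_{-\alpha},\qquad \fl_\alpha=[\g_\alpha,\g_{-\alpha}].
\]
For $X\in\fn$ and $Y\in\cn$, let $X_\alpha\in\g_\alpha$ and $Y_\alpha\in\g_{-\alpha}$ be their components, and let $\pi X\in V$ and $\pi Y\in\check V$ be their projections. The map $\pi\circ\log:N\to V$ is a homomorphism.

Each $\fl_\alpha$ is an $\Ad M$-invariant ideal of $\fz$. For $\Theta\subset\Pi$, the spaces $\g_{\pm\alpha}$ with $\alpha\in\Theta$ generate the subalgebra
\begin{equation}\label{e:theta}
\g_\Theta=\cn_\Theta\oplus\fl_\Theta\oplus\fn_\Theta,\qquad\fl_\Theta=\sum_{\alpha\in\Theta}\fl_\alpha,
\end{equation}
where $\fn_\Theta$ and $\cn_\Theta$ involve the roots in the span of $\Theta$. As $\g_\Pi$ is an ideal and $G$ has no compact factors, $\fl_\Pi=\fz$. So if $|\rho|_\alpha$ is the norm of $d\rho|_{\fl_\alpha}$, then
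\begin{equation}\label{e:rho}
c|\rho|\le\max_{\alpha\in\Pi}|\rho|_\alpha\le|\rho|.
\end{equation}

An element of the open cell $\check NZN$ is written $h=\exp(Y(h))\,z(h)\,n(h)$. For $R\ge2$, we say that $h$ is \emph{$R$-bounded} if it lies in this cell and its three factors have norm at most $R$. Since $\|\zeta\|\le\|\zeta n\|$ for $\zeta\in Z$ and $n\in N$,
\begin{equation}\label{e:bdd}
\text{every } h\in\check NZN\text{ is }C(1+|Y(h)|)^C\|h\|^2\text{-bounded.}
\end{equation}
An element $me^v\in Z$ is \emph{$t$-contracting} if $e^{-\alpha(v)}\le t$ for all $\alpha\in\Pi$. The next lemma is a form of Benoist's product estimate \cite{Be1}.

\begin{lemma}\label{l:product}
For each $s\ge1$ there is $C_s$ with the following property. Let $h_1,\dots,h_s$ be $R$-bounded and $b_1,\dots,b_s\in Z$ be $t$-contracting, with $R^{C_s}t\le1$. Then $g=h_1b_1\cdots h_sb_s$ is loxodromic, and a representative $\hat\lambda(g)$ lies within $R^{C_s}t$ of $z(h_1)b_1\cdots z(h_s)b_s$.
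\end{lemma}

\begin{proof}
Write $n(h_j)\exp Y=\exp(\Ad(n(h_j))Y)\,n(h_j)$ and decompose the first factor near the identity. This gives $C_1$ such that, for $Y\in\cn$ with $|Y|\le R^{-C_1}$,
\[
|Y(h_j\exp Y)|\le R^{C_1},\qquad d\bigl(z(h_j\exp Y),z(h_j)\bigr)\le R^{C_1}|Y|.
\]
Since $\Ad b_j$ has norm at most $t$ on $\cn$, each $h_jb_j$ maps $\{\exp(Y)P:|Y|\le R^{C_1}\}$ into itself. By Brouwer's theorem, $g$ fixes a point $\exp(Y)P$ of this set. Then $g\exp Y=\exp(Y)\zeta n$ with $n\in N$ and $\zeta=\zeta_1b_1\cdots\zeta_sb_s$, where $d(\zeta_j,z(h_j))\le R^{2C_1}t$. If $C_s$ is large, $\zeta\in M\exp(\intr\fa^+)$, and so $\zeta n$ is conjugate to $\zeta$ under $N$.
\end{proof}

Fix a proximal irreducible representation $W$ of $G$ whose highest restricted weight $\chi$ is regular \cite{Ti}. Give it a $K$-invariant inner product for which $A$ acts symmetrically. Let $e_+$ be a unit highest weight vector and $e^*=\langle\cdot,e_+\rangle$. The open cell is $\{g:e^*(ge_+)\ne0\}$. Solving for the root components in order of height gives
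\begin{equation}\label{e:proper}
|Y|\le C\|\exp(Y)e_+\|^C,\qquad |X|\le C\|e^*\circ\exp X\|^C\qquad(Y\in\cn,\ X\in\fn).
\end{equation}
Extend $\chi$ by zero on $\operatorname{Lie}(M)$. By regularity, $(x,y)\mapsto\sum_\alpha\chi([x_\alpha,y_\alpha])$ is a nondegenerate pairing of $V$ with $\check V$, which we denote by $x\cdot y$. For $x\in V$ and $y\in\check V$, comparing weights gives
\begin{equation}\label{e:affine}
\exp(X)\,ye_+=ye_++(\pi X\cdot y)e_+,\qquad e^*\bigl(x\exp(Y)e_+\bigr)=x\cdot\pi Y.
\end{equation}

\subsection{Random walks}
Fix an admissible $\mu$. We use the following classical results of Guivarc'h, Raugi, Le Page and Goldsheid--Margulis; see \cite[Chapters 10--14]{BQ}.

\begin{proposition}\label{p:facts}
The Lyapunov vector $\lambda_\mu$ lies in $\intr\fa^+$, and the following hold.
\begin{enumerate}
\item For each $\varepsilon>0$, $\PP(\|\kappa(S_n)-n\lambda_\mu\|>\varepsilon n)$ decays exponentially.
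\item For each small $\omega>0$ there is $\theta<1$ such that, for $\alpha\in\Pi$ and $k,k'\in K$,
\[
\E\,e^{-\omega\alpha(\sigma(S_n,k))}\le C\theta^n,\qquad \E\,d(S_nkP,S_nk'P)^\omega\le C\theta^nd(kP,k'P)^\omega.
\]
\item For unit vectors $u\in W$, $u^*\in W^*$ and $s\ge e^{-n}$,
\[
\PP\bigl(|u^*(S_nu)|\le s\|S_n\|_W\bigr)\le Cs^c.
\]
\item $(\lambda(S_n)-n\lambda_\mu)/\sqrt n$ converges in law to a nondegenerate Gaussian on $\fa$. For the character $\rho=e^{\ii\psi}$ with $\psi\in\fa^*$ small, $\|\cP_\rho^n\|_{C^\omega(\rho)}\le Ce^{-cn\|\psi\|^2}$.
\end{enumerate}
\end{proposition}

Part (3) is the finite-time form of the H\"older regularity of stationary measures. Part (4) is used only for Theorem \ref{t:llt}(2). We fix $\omega\le1/2$ so small that (2) holds and that the finitely many moments $\int\|g\|^{C\omega}d\mu$ occurring below are finite.

An affine function is called \emph{normalized} if its linear part has norm one.

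\begin{lemma}\label{l:bruhat}
Let $k,l\in K$ and $1\le R\le e^n$, and let $L$ be a normalized affine function on $\check V$. Outside an event of probability at most $CR^{-c}$, the element $lS_nk$ lies in the open cell, and $Y=Y(lS_nk)$ satisfies $|Y|\le R$ and $|L(\pi Y)|>1/R$.
\end{lemma}

\begin{proof}
We have $\exp(Y)e_+=lS_nke_+/e^*(lS_nke_+)$. The first two claims thus follow from \eqref{e:proper} and Proposition \ref{p:facts}(3). By \eqref{e:affine}, $L(\pi Y)=u^*(\exp(Y)e_+)$ for some $u^*$ with $\|u^*\|\ge c$. Hence $|L(\pi Y)|\ge|u^*(lS_nke_+)|/\|S_n\|_W$, and the same proposition applies.
\end{proof}

\section{The Iwasawa coordinate and the bilinear estimate}\label{s:flat}

In this section we attach a random vector $x\in V$ to the walk and show that its Fourier transform is small on average over any polynomially spread set of frequencies.

\subsection{The Iwasawa coordinate}
Fix $k\in K$ and write the Iwasawa decomposition
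\[
S_nk=k_na_n\exp X_n,\qquad x_n=\pi X_n\in V,\qquad D_n=\Ad(a_n^{-1})|_V.
\]
Thus $D_n$ acts on $\g_\alpha$ by the scalar $e^{-\alpha(\sigma(S_n,k))}$. If $g_{n+1}k_n=k_{n+1}a\exp X$, then
\begin{equation}\label{e:rec}
a_{n+1}=aa_n,\qquad x_{n+1}=x_n+D_n\pi X,
\end{equation}
with $\|a\|\le\|g_{n+1}\|$ and $|X|\le C\|g_{n+1}\|^C$. Let $\E_j$ be the expectation with $g_1,\dots,g_j$ held fixed. Under $\E_j$, the process $\bigl(D_j^{-1}D_{j+m},\,D_j^{-1}(x_{j+m}-x_j)\bigr)_{m\geq 0}$ is a copy of $(D_m,x_m)_{m\geq 0}$ started from $k_j$. The following estimates are uniform in $k$, so they apply to these copies too.

\begin{lemma}\label{l:x}
The sequence $x_n$ converges almost surely to some $x\in V$, and:
\begin{enumerate}
\item $\E\|D_n\|^\omega+\E|x_{n+1}-x_n|^\omega+\E|x-x_n|^\omega\le C\theta^n$;
\item $\PP(|X_n|>R)\le CR^{-c}$ for $1\le R\le e^n$;
\item for each $\delta\in(0,1)$ there is $c_\delta>0$ such that $|\E e^{\ii\xi(x)}|\le1-c_\delta$ for all $\xi\in V^*$ with $\delta\le|\xi|\le1/\delta$.
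\end{enumerate}
\end{lemma}

\begin{proof}
Convergence and (1) follow from \eqref{e:rec} and Proposition \ref{p:facts}(2). For (2), use $\|e^*\circ\exp X_n\|\le\|S_n\|_W/\|S_nke_+\|$ together with \eqref{e:proper} and Proposition \ref{p:facts}(3).

For (3), let $L(x)=t+x\cdot y$ be a normalized affine function on $V$ and put $u=te_++ye_+$, so that $\|u\|\ge c$. By \eqref{e:affine}, $S_nku=k_na_n(L(x_n)e_++ye_+)$. Therefore
\[
\|S_nku\|\le\|S_n\|_W\bigl(|L(x_n)|+C\|D_n\|\bigr).
\]
Applying Proposition \ref{p:facts}(3) and letting $n\to\infty$, we get $\PP(|L(x)|<s)\le Cs^c$ for all $s>0$.

Choose $R$ with $\PP(|x|>R)\le1/4$ for all $k$. For $t\in\R$ and $s<1$, the event that $|x|\le R$ and $\xi(x)$ is within $s$ of $t+2\pi\mathbb Z$ is covered by $R/\delta+2$ slabs, each of probability at most $C(s/\delta)^c$. For small $s=s(\delta)$ its probability is at most $1/4$. Hence $\operatorname{Re}\E e^{\ii(\xi(x)-t)}\le(1+\cos s)/2$ for every $t$.
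\end{proof}

\subsection{Frequencies without cancellation}
Fix $\tau\in(\theta,1)$. For $\eta\in V^*$ define
\begin{gather*}
F_j(\eta)=\E_je^{\ii\eta(x)},\qquad G_j(\eta)=e^{-\ii\eta(x_j)}F_j(\eta),\\
Q_j(\eta)=(1-\tau)\sum_{m\ge0}\tau^m\,\E_j|F_{j+m}(\eta)|^2.
\end{gather*}
Since $F_j$ is a martingale,
\begin{equation}\label{e:Q}
|F_j|^2\le Q_j\le\E_jQ_{j+1}\le1,\qquad \E_j|F_{j+m}|^2\le\E_jQ_{j+m}\le\tau^{-m}Q_j.
\end{equation}
Put $q_j=Q_j/\E_jQ_{j+1}\in[0,1]$, with $0/0=0$. Then $Q_n\prod_{j<n}q_j$ is a martingale, so
\begin{equation}\label{e:mart}
|F_0(\eta)|^2\le Q_0(\eta)\le\E\prod_{j<n}q_j(\eta)\qquad(n\ge1).
\end{equation}
We use $Q_j$ in place of $|F_j|^2$ because it also controls the oscillation of $G_j$.

\begin{lemma}\label{l:holder}
For all $\eta,\eta'\in V^*$,
\[
|G_j(\eta')-G_j(\eta)|\le C\,|(\eta'-\eta)D_j|^{\omega/2}\,Q_j(\eta)^{1/2}.
\]
\end{lemma}

\begin{proof}
For $n\ge j$ let $T_n=\E_j\bigl[e^{\ii\eta'(x_n-x_j)}e^{\ii\eta(x-x_n)}\bigr]$. Then $T_j=G_j(\eta)$ and $T_n\to G_j(\eta')$. Conditioning on $g_1,\dots,g_{n+1}$ gives
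\[
|T_{n+1}-T_n|\le\E_j\Bigl[\bigl|e^{\ii(\eta'-\eta)(x_{n+1}-x_n)}-1\bigr|\,|F_{n+1}(\eta)|\Bigr].
\]
Use Cauchy--Schwarz, the inequality $|e^{\ii s}-1|^2\le4|s|^\omega$, Lemma \ref{l:x}(1) and \eqref{e:Q}. The right side is then at most $C|(\eta'-\eta)D_j|^{\omega/2}(\theta/\tau)^{(n-j)/2}Q_j(\eta)^{1/2}$. Sum over $n$.
\end{proof}

\begin{lemma}[Separation]\label{l:sep}
For each $\delta\in(0,1)$ there is $\varkappa>0$, independent of $j$, $k$ and $g_1,\dots,g_j$, such that
\[
q_j(\eta)>1-\varkappa\ \text{ and }\ q_j(\eta')>1-\varkappa\quad\Longrightarrow\quad|(\eta'-\eta)D_j|\notin[\delta,1/\delta].
\]
\end{lemma}

\begin{proof}
Suppose that $q_j(\eta)>1-\varkappa\ge1/2$ and $\delta\le|(\eta'-\eta)D_j|\le1/\delta$. We show that $|F_j(\eta')|<|F_j(\eta)|$ if $\varkappa$ is small. Exchanging $\eta$ and $\eta'$ then proves the lemma.

Write $Q=Q_j(\eta)>0$ and $u_m=\E_j|F_{j+m}(\eta)|^2$. The sequence $u_m$ is nondecreasing and
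\[
(1-\tau)\sum_{m\ge0}\tau^m(u_{m+1}-u_m)=\E_jQ_{j+1}(\eta)-Q\le2\varkappa Q.
\]
It follows that $Q-u_0=\sum_m\tau^{m+1}(u_{m+1}-u_m)\le C\varkappa Q$. For small $\varkappa$ we obtain
\begin{equation}\label{e:rigid}
Q\le2|F_j(\eta)|^2,\qquad\E_j|F_{j+m}(\eta)-F_j(\eta)|^2=u_m-u_0\le C\varkappa\tau^{-m}Q.
\end{equation}
Start from $F_j(\eta')=\E_j[e^{\ii\eta'(x_{j+m})}G_{j+m}(\eta')]$ and make three replacements.
\begin{itemize}
\item Replace $G_{j+m}(\eta')$ by $G_{j+m}(\eta)$. By Lemma \ref{l:holder}, Cauchy--Schwarz, Lemma \ref{l:x}(1) and \eqref{e:Q}, the error is at most $C(\delta^{-\omega}\theta^m\tau^{-m}Q)^{1/2}$. The integrand becomes $e^{\ii(\eta'-\eta)(x_{j+m})}F_{j+m}(\eta)$.
\item Replace $F_{j+m}(\eta)$ by $F_j(\eta)$. By \eqref{e:rigid}, the error is at most $C(\varkappa\tau^{-m}Q)^{1/2}$.
\item Replace $x_{j+m}$ by $x$. By Lemma \ref{l:x}(1), the error is at most $C(\delta^{-\omega}\theta^mQ)^{1/2}$.
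\end{itemize}
We are left with $F_j(\eta)\,\E_je^{\ii(\eta'-\eta)(x)}$. By Lemma \ref{l:x}(3) and \eqref{e:rigid},
\[
|F_j(\eta')|\le|F_j(\eta)|\Bigl(1-c_\delta+C\delta^{-\omega/2}(\theta/\tau)^{m/2}+C\varkappa^{1/2}\tau^{-m/2}\Bigr),
\]
and $F_j(\eta)\neq0$. Choose first $m$ large and then $\varkappa$ small.
\end{proof}

\subsection{The bilinear estimate}

\begin{proposition}\label{p:bilinear}
For each $b>0$ there are $C,c>0$ with the following property. Let $k\in K$ and $T\ge2$. Let $\nu$ be a measure of mass at most one on $\{\eta\in V^*:|\eta|\le T\}$ which gives mass at most $T^{-b}$ to every ball of radius $2$. Then every square integrable function $\phi$ of $(g_j)_{j\ge1}$ satisfies
\[
\int\bigl|\E[e^{\ii\eta(x)}\phi]\bigr|^2\,d\nu(\eta)\le CT^{-c}\,\E|\phi|^2.
\]
\end{proposition}

\begin{proof}
Let $U\phi(\eta)=\E[e^{\ii\eta(x)}\phi]$. The operator $UU^*$ on $L^2(\nu)$ has kernel $F_0(\eta-\eta')$. Its Hilbert--Schmidt norm gives $\|U\|^4\le\int|F_0|^2d\nu'$, where $\nu'$ is the image of $\nu\times\nu$ under subtraction. The measure $\nu'$ is carried by $\{|\eta|\le2T\}$ and has the same bound on balls. By \eqref{e:mart}, it suffices to find $n$ such that
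\begin{equation}\label{e:goal}
\E\int\prod_{j<n}q_j(\eta)\,d\nu'(\eta)\le CT^{-c}.
\end{equation}

Take $n=\lceil C_1\log T\rceil$, where $C_1$ is so large that $\PP(\|D_n\|>1/(2T))\le C/T$. Let $\varepsilon>0$ be small, to be chosen below. Put $\ell_j=\log\|g_{j+1}\|$, and choose $R\ge2$ with $\E\exp(\omega\ell_0\mathbf 1_{\ell_0>R})\le e^{\omega\varepsilon/2}$. By Markov's inequality, outside an event of probability at most $CT^{-c}$ we have
\begin{equation}\label{e:path}
\|D_n\|\le\frac1{2T},\qquad\sum_{j<n}\ell_j\mathbf 1_{\ell_j>R}\le\varepsilon n.
\end{equation}
Fix a path satisfying \eqref{e:path}. Take $\varkappa$ from Lemma \ref{l:sep} with $\delta=e^{-R}/2$, and set
\[
I(\eta)=\{j<n:q_j(\eta)\le1-\varkappa\}.
\]
The frequencies with $\#I(\eta)>\varepsilon n/R$ contribute at most $(1-\varkappa)^{\varepsilon n/R}\le T^{-c}$ to the inner integral in \eqref{e:goal}.

Now fix $I$ with $\#I\le\varepsilon n/R$ and let $E_I=\{|\eta|\le2T:I(\eta)=I\}$. For $j=n,n-1,\dots,0$ we partition $E_I$ into pieces of diameter at most $2$ in the Euclidean norm $|\eta|_j=|\eta D_j|$. For $j=n$ one piece suffices. By \eqref{e:rec}, a piece of level $j+1$ has $|\cdot|_j$-diameter at most $2e^{\ell_j}$. If $j\notin I$ and $\ell_j\le R$, this is at most $1/\delta$. Lemma \ref{l:sep} then shows that the diameter is at most $\delta$, and we keep the piece. For any other $j$, we cut it into at most $(5e^{\ell_j})^{d}\le e^{2d\max(R,\ell_j)}$ pieces, where $d=\dim V$.

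By \eqref{e:path}, there are at most $e^{4d\varepsilon n}$ pieces at level $0$. Hence $\nu'(E_I)\le e^{4d\varepsilon n}T^{-b}$. The number of sets $I$ is at most $e^{h(\varepsilon)n}$, where $h(\varepsilon)=-\varepsilon\log\varepsilon-(1-\varepsilon)\log(1-\varepsilon)$. Choose $\varepsilon$ so that $C_1(4d\varepsilon+h(\varepsilon))\le b/2$. The sets $E_I$ then have total mass at most $CT^{-b/2}$, which proves \eqref{e:goal}.
\end{proof}

\section{Linearization of the rectangular holonomy}

Up to parametrization, $z(\exp X\exp Y)$ is the $MA$-valued rectangular holonomy, whose $\fa$-component is differentiated in \cite[\S5]{OS}. The numbers $|\rho|_\alpha$ may have very different sizes, so we need a first-order expansion whose remainder respects the ideals $\fl_\alpha$.

\begin{lemma}\label{l:linear}
Let $R\ge1$, and let $X\in\fn$ and $Y\in\cn$ have norm at most $R$. Let $v\in\fa$, $t_\alpha=e^{-\alpha(v)}$ and $t=\max_{\alpha\in\Pi} t_\alpha$. If $R^2t$ is sufficiently small, then
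\[
\exp X\,\exp(\Ad(e^v)Y)\in\exp(Y')\exp(\Xi)N
\]
with $Y'\in\cn$, $|Y'|\le1$, and
\[
\Xi=\sum_{\alpha\in\Pi}\bigl(t_\alpha[X_\alpha,Y_\alpha]+E_\alpha\bigr),\qquad E_\alpha\in\fl_\alpha,\quad|E_\alpha|\le CR^4t\,t_\alpha.
\]
\end{lemma}

\begin{proof}
For $s\in\R^\Pi$, let $\Delta_s$ act on $\g_{-\beta}$, where $\beta=\sum p_\alpha\alpha$ is a positive root, by $s^p=\prod s_\alpha^{p_\alpha}$. Then $\Ad(e^v)Y=\Delta_{(t_\alpha)}Y$. Conjugate by the element $a\in A$ with $\alpha(\log a)=-\log R$ for all $\alpha\in\Pi$. This leaves $\Xi$ unchanged and replaces $X,Y,t_\alpha$ by $\Ad(a)X$, $\Ad(a^{-1})Y$, $R^2t_\alpha$. Conjugating back only shrinks $Y'$. We may therefore assume $R=1$.

The function $\Xi(s)=\log z(\exp X\exp\Delta_sY)$ is jointly analytic near the compact set $\{|X|,|Y|\le1,\ s=0\}$ and vanishes at $s=0$. The same is true of $Y'$. Thus $\Xi(s)=\sum_{p\ne0}s^p\,\Xi_p$ with $|\Xi_p|\le C^{|p|}$. The linear part is the $\fz$-component of $\sum_\alpha s_\alpha\Ad(\exp X)Y_\alpha$, namely $\sum_\alpha s_\alpha[X_\alpha,Y_\alpha]$.

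Suppose that $s$ is small and supported in $\Theta\subset\Pi$, so that $\Delta_sY\in\cn_\Theta$. Write $\exp X=n_1n_2$, where $n_1\in\exp\fn_\Theta$ and $n_2$ lies in the unipotent radical of the corresponding parabolic subgroup. That radical is normalized by $\exp\cn_\Theta$, so
\[
\exp X\exp\Delta_sY\in\exp(\Ad(n_1)\Delta_sY)N.
\]
As $\Ad(n_1)\Delta_sY$ is a small element of $\g_\Theta$, \eqref{e:theta} gives $\Xi(s)\in\fl_\Theta$. Consequently $\Xi_p\in\fl_{\operatorname{supp}p}$. Write $\Xi_p=\sum_{\alpha\in\operatorname{supp}p}\Xi_{p,\alpha}$ with $\Xi_{p,\alpha}\in\fl_\alpha$ and $|\Xi_{p,\alpha}|\le C|\Xi_p|$. Then $E_\alpha=\sum_{|p|\ge2,\,p_\alpha\ge1}s^p\,\Xi_{p,\alpha}$, evaluated at $s=(t_\alpha)$, has the required properties.
\end{proof}

Near the identity, a representation of large highest weight behaves like a superposition of characters. We use this classical principle in the following form.

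\begin{lemma}[Coherent states]\label{l:coherent}
Let $(\rho,H)$ be an irreducible unitary representation of $Z$. There are a finite measure space $\Omega$, a linear isometry $J:H\to L^2(\Omega)$ and a measurable family $(\ell_p)_{p\in\Omega}$ in $\fz^*$ such that $\ell_p|_{\fl_\alpha}$ has norm $|\rho|_\alpha$ for all $p$ and $\alpha$, and
\[
\bigl\|J\rho(\exp\Xi)-e^{\ii\ell_\bullet(\Xi)}J\bigr\|\le C\sum_{\alpha\in\Pi}|\rho|_\alpha^{1/2}|\Xi_\alpha|
\]
whenever $\Xi=\sum_\alpha\Xi_\alpha$ with $\Xi_\alpha\in\fl_\alpha$.
\end{lemma}

\begin{proof}
The irreducible summands of $\rho|_{M^\circ A}$ are conjugate under $M$, so they all have the same norms $|\cdot|_\alpha$ as $\rho$. Taking a disjoint union of measure spaces, we may assume that $\rho|_{M^\circ A}$ is irreducible.

Let $v_+$ be a unit highest weight vector and define $\ell\in\fz^*$ by $\ii\ell(\Xi)=\langle d\rho(\Xi)v_+,v_+\rangle$. Every element of $\fl_\alpha$ is conjugate into a fixed Cartan subalgebra of $\fz$, and all weights lie in the convex hull of the Weyl orbit of $\ell$. Hence $\ell|_{\fl_\alpha}$ has norm $|\rho|_\alpha$. For a standard root triple $(E_\beta,H_\beta,E_{-\beta})$ of $\fl_\alpha\otimes\mathbb C$ with $\beta>0$, we have $d\rho(E_\beta)v_+=0$ and $\|d\rho(E_{-\beta})v_+\|^2=|\ell(H_\beta)|\le C|\rho|_\alpha$. Thus $w(\Xi)=d\rho(\Xi)v_+-\ii\ell(\Xi)v_+$ satisfies $\|w(\Xi)\|\le C|\rho|_\alpha^{1/2}|\Xi|$ on $\fl_\alpha$.

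Take $\Omega=M^\circ$ with its Haar probability measure, and set
\[
J\phi(m)=\sqrt{\dim H}\,\langle\phi,\rho(m)v_+\rangle,\qquad\ell_m=\ell\circ\Ad m^{-1}.
\]
By Schur orthogonality, $\sqrt{\dim H}\,\langle\phi,\rho(\cdot)w\rangle$ has $L^2$-norm $\|\phi\|\|w\|$ for every $w\in H$. In particular $J$ is an isometry. Moreover,
\[
J\,d\rho(\Xi_\alpha)\phi(m)-\ii\ell_m(\Xi_\alpha)J\phi(m)=-\sqrt{\dim H}\,\bigl\langle\phi,\rho(m)\,w(\Ad(m^{-1})\Xi_\alpha)\bigr\rangle.
\]
Expanding $\Ad(m^{-1})\Xi_\alpha$ in an orthonormal basis of $\fl_\alpha$ bounds the $L^2$-norm of the right side by $C|\rho|_\alpha^{1/2}|\Xi_\alpha|\|\phi\|$. Finally, integrate the derivative of $s\mapsto e^{\ii(1-s)\ell_\bullet(\Xi)}J\rho(\exp s\Xi)$ over $[0,1]$.
\end{proof}

\section{Proof of the spectral gap}

We begin with the usual Lasota--Yorke inequality. Note that $\|\cP_\rho f\|_\infty\le\|f\|_\infty$.

\begin{lemma}\label{l:LY}
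For $f\in C^\omega(\rho)$ and $n\ge0$,
\[
[\cP_\rho^nf]\le C(1+|\rho|)^\omega\|f\|_\infty+C\theta^n[f].
\]
\end{lemma}

\begin{proof}
Give $G/P=K/M$ the quotient distance. Let $k,k'\in K$ and $d_j=d(S_jkP,S_jk'P)$. Write $S_jk\in k_ja_jN$ as before, and $S_jk'\in k_j'\zeta_jN$ with $\zeta_j\in Z$ and $d(k_j,k_j')=d_j$. Then $d(\zeta_0,e)\le2d(k,k')$. The $K$- and $A$-components of $gk$ are $C\|g\|^C$-Lipschitz in $k$, so
\[
d(a_{j+1},\zeta_{j+1})\le d(a_j,\zeta_j)+C\|g_{j+1}\|^Cd_j.
\]
Since $\min(2,s)\le2s^\omega$, it follows that $\|f(S_nk)-f(S_nk')\|$ is at most
\[
[f]\,d_n^\omega+C(1+|\rho|)^\omega\|f\|_\infty\Bigl(d(k,k')^\omega+\sum_{j<n}\|g_{j+1}\|^{C\omega}d_j^\omega\Bigr).
\]
Take expectations and apply Proposition \ref{p:facts}(2).
\end{proof}

For $|\rho|\ge1$ put $\|f\|_\rho=\|f\|_\infty+|\rho|^{-\omega}[f]$. The central estimate is the following.

\begin{proposition}\label{p:core}
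If $|\rho|$ is sufficiently large, there is an integer $n_\rho\le C\log|\rho|$ such that $\|\cP_\rho^{n_\rho}f\|_\infty\le C|\rho|^{-c}\|f\|_\rho$ for all $f\in C^\omega(\rho)$.
\end{proposition}

\begin{proof}
Write $\Lambda=|\rho|$, normalize $\|f\|_\rho=1$, and fix $k_0\in K$. Call an event or an error \emph{negligible} if its probability or size is at most $C\Lambda^{-c}$. Put
\[
\varepsilon=\frac{\min_{\alpha\in\Pi}\alpha(\lambda_\mu)}{40\max_{\alpha\in\Pi}\alpha(\lambda_\mu)},\qquad R=\Lambda^\varepsilon,\qquad T=\Lambda^{4\varepsilon}.
\]

\emph{Step 1: the three blocks.}
Let $q$ be the least integer with $\max_\alpha|\rho|_\alpha e^{-q\alpha(\lambda_\mu)}\le\Lambda^\varepsilon$. This maximum is then at least $c\Lambda^\varepsilon$. By \eqref{e:rho}, for large $\Lambda$ we have $q\min_\alpha\alpha(\lambda_\mu)\ge30\varepsilon\log\Lambda$ and $q\le C\log\Lambda$. Let $n=\lceil C_2\log\Lambda\rceil$, where $C_2\ge1$ is so large that, by Lemma \ref{l:x}, the conditions
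\begin{equation}\label{e:left}
|X_n|\le R,\qquad\|D_n\|\le\Lambda^{-2},\qquad|x-x_n|\le\Lambda^{-1}
\end{equation}
fail with negligible probability for every starting point in $K$. Set $n_\rho=2n+q$. Then
\[
\cP_\rho^{n_\rho}f(k_0)=\E f(S_nwhk_0),
\]
where $w$ and $h$ have laws $\mu^{*q}$ and $\mu^{*n}$, and $(g_j)$, $w$, $h$ are independent.

Write $w=ke^vl$ with $k,l\in K$ and $v=\kappa(w)$. Put $t_\alpha=e^{-\alpha(v)}$, $t=\max_\alpha t_\alpha$ and $T_0=\max_\alpha|\rho|_\alpha t_\alpha$. By Proposition \ref{p:facts}(1), outside a negligible event,
\begin{equation}\label{e:middle}
t\le\Lambda^{-20\varepsilon},\qquad\Lambda^{\varepsilon/2}\le T_0\le\Lambda^{2\varepsilon}.
\end{equation}
Fix such a $w$, and use the notation of Section \ref{s:flat} with starting point $k$. Call $h$ \emph{good} if $lhk_0\in\exp(Y)\zeta_hN$ with $Y\in\cn$, $|Y|\le R$ and $\zeta_h\in Z$. By Lemma \ref{l:bruhat}, $h$ is good outside a negligible event. Put $y=\pi Y$.

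\emph{Step 2: linearization.}
Assume that $h$ is good and \eqref{e:left} holds. By Lemma \ref{l:linear},
\begin{align*}
S_nwhk_0&\in k_na_n\exp X_n\,\exp(\Ad(e^v)Y)\,e^v\zeta_hN\\
&=k_n\exp(\Ad(a_n)Y')\,a_n\exp(\Xi)\,e^v\zeta_hN.
\end{align*}
Here $|\Ad(a_n)Y'|\le\Lambda^{-2}$. Deleting this factor changes the value of $f$ by at most $C\Lambda^{-2\omega}[f]+C\Lambda^{-1}$, which is negligible. Next let
\[
\Xi_0=\sum_{\alpha\in\Pi}t_\alpha[(x_n)_\alpha,y_\alpha].
\]
By Lemma \ref{l:linear} and \eqref{e:middle},
\[
\|\rho(\exp\Xi)-\rho(\exp\Xi_0)\|\le\|d\rho(\Xi-\Xi_0)\|\le CR^4tT_0\le C\Lambda^{-14\varepsilon}.
\]
Up to a negligible error, we therefore have
\[
f(S_nwhk_0)=\rho(e^v\zeta_h)^{-1}\rho(\exp(-\Xi_0))f(S_nk).
\]
The first factor is unitary and does not depend on $(g_j)$. Let $\phi$ equal $f(S_nk)$ on the event \eqref{e:left} and zero elsewhere. It remains to show that
\begin{equation}\label{e:remain}
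\E_h\Bigl[\mathbf 1_{h\text{ good}}\,\bigl\|\E_g[\rho(\exp(-\Xi_0))\phi]\bigr\|^2\Bigr]
\end{equation}
is negligible, where $\E_h$ and $\E_g$ integrate over $h$ and $(g_j)$ respectively.

\emph{Step 3: cancellation.}
Take $\Omega,J,\ell_p$ from Lemma \ref{l:coherent}, and define $\eta_{p,y}\in V^*$ by
\[
\eta_{p,y}(u)=-\sum_{\alpha\in\Pi}t_\alpha\,\ell_p([u_\alpha,y_\alpha]).
\]
Since the brackets $[u_\alpha,y_\alpha]$ span $\fl_\alpha$, this bilinear form in $(u,y)$ has norm between $cT_0$ and $CT_0$. In particular $|\eta_{p,y}|\le CT_0R\le T$ for good $h$. In $L^2(\Omega)$, the function $J\E_g[\rho(\exp(-\Xi_0))\phi]$ differs from
\[
p\longmapsto\E_g\bigl[e^{\ii\eta_{p,y}(x)}J\phi(p)\bigr]
\]
by at most $CR^2(tT_0)^{1/2}+T\Lambda^{-1}$, which is negligible. The first term comes from Lemma \ref{l:coherent}, and the second from replacing $x_n$ by $x$.

Fix $p$, and let $\nu_p$ be the law of $\eta_{p,y}$ restricted to good $h$. Choose a unit vector $u\in V$ for which $y\mapsto\eta_{p,y}(u)$ has norm at least $cT_0$. If $\eta_{p,y}$ lies in a given ball of radius $2$, then $|L(y)|\le C/T_0$ for a fixed normalized affine function $L$. By Lemma \ref{l:bruhat} and \eqref{e:middle}, that ball has $\nu_p$-mass at most $CT_0^{-c}\le T^{-b}$, for a constant $b>0$ and large $\Lambda$. Proposition \ref{p:bilinear} gives
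\[
\E_h\Bigl[\mathbf 1_{h\text{ good}}\,\bigl|\E_g[e^{\ii\eta_{p,y}(x)}J\phi(p)]\bigr|^2\Bigr]\le CT^{-c}\,\E_g|J\phi(p)|^2.
\]
Integrate over $p$. Since $J$ is an isometry and $\|\phi\|\le1$, \eqref{e:remain} is negligible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gap}]
For $|\rho|\ge1$, Lemma \ref{l:LY} gives $\|\cP_\rho^nf\|_\rho\le C\|f\|_\infty+C\theta^n\|f\|_\rho$. Thus the powers of $\cP_\rho$ are uniformly bounded in the norm $\|\cdot\|_\rho$. Apply this inequality to $\cP_\rho^{n_\rho}f$ and use Proposition \ref{p:core}. We find $\Lambda_0$ and $c_1\in(0,1/2]$ such that, for $|\rho|\ge\Lambda_0$, some positive integer $n'\le C\log|\rho|$ satisfies $\|\cP_\rho^{n'}\|_\rho\le|\rho|^{-c_1}$. Iterating gives $\|\cP_\rho^n\|_\rho\le C|\rho|^{c_1}e^{-cn}$ for all $n$. Changing norms costs a factor $|\rho|^\omega$, so the theorem holds for $|\rho|\ge\Lambda_0$.

The representations with $\varepsilon\le|\rho|\le\Lambda_0$ involve finitely many representations of $M$ and a compact set of characters of $A$. After restricting functions to $K$, the operator $\cP_\rho$ is norm continuous in the character. It therefore suffices to show that each such $\cP_\rho$ has spectral radius less than one. By Lemma \ref{l:LY} and Hennion's theorem \cite{He}, its spectral radius is at most one and its essential spectral radius is at most $\theta$. We only need to exclude eigenvalues of modulus one.

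Suppose that $\cP_\rho f=uf$ with $|u|=1$ and $\|f\|_\infty=1$. Choose $k\in K$ such that $\phi=f(k)$ is a unit vector. By strict convexity, $f(S_nk)=u^n\phi$ almost surely. Hence
\[
\cP_{\rho^{\otimes j}}^nf^{\otimes j}(k)=u^{jn}\phi^{\otimes j}\qquad(j,n\ge1).
\]
Letting $n\to\infty$, we see from the case already proved that $\phi^{\otimes j}$ has no component in any irreducible summand $\rho'$ with $|\rho'|\ge\Lambda_0$. For unit $\Xi\in\fz$ this gives
\[
\Lambda_0^2\ge\|d\rho^{\otimes j}(\Xi)\phi^{\otimes j}\|^2=j\|d\rho(\Xi)\phi\|^2+j(j-1)|\langle d\rho(\Xi)\phi,\phi\rangle|^2.
\]
As $j$ is arbitrary, $\phi$ is fixed by $M^\circ A$. Irreducibility then forces $|\rho|=0$, a contradiction.
\end{proof}

\begin{remark}
Li's theorem also allows a small real twist, and this follows formally. For a unit form $\psi\in\fa^*$, the operator $\cP^n_{\rho\otimes e^{s\psi}}$ is holomorphic in $s$ on a small disc, with norm at most $C(1+|\rho|)e^{Cn}$. If $|\rho|\ge\varepsilon$, Theorem \ref{t:gap} applies on the imaginary diameter. The two-constants theorem on each half-disc gives the bound $C(1+|\rho|)e^{-cn/2}$ on a smaller disc independent of $\rho$ and $\psi$.
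\end{remark}

\section{Conclusion}

We first apply the spectral gap to the Bruhat component $z$. Fix a smooth function $\vartheta:\cn\to[0,1]$ equal to $1$ for $|Y|\le1$ and to $0$ for $|Y|\ge2$. For $R\ge1$, put $\vartheta_R(g)=\vartheta(Y(g)/R)$ on the open cell and $\vartheta_R=0$ elsewhere. For $l\in K$ and a unit vector $\phi\in H$, the function
\[
f(g)=\vartheta_R(lg)\,\rho(z(lg))^{-1}\phi
\]
lies in $C^\omega(\rho)$. It satisfies $\|f\|_\infty\le1$ and, by \eqref{e:bdd}, $[f]\le CR^C(1+|\rho|)$. For $k,l\in K$ and $|\rho|\ge\varepsilon$, Theorem \ref{t:gap} therefore gives
\begin{equation}\label{e:fourier}
\bigl\|\E\bigl[\vartheta_R(lS_nk)\,\rho(z(lS_nk))\bigr]\bigr\|\le CR^C(1+|\rho|)^2e^{-cn},
\end{equation}
with constants depending on $\varepsilon$. Let $B(s)$ be the ball of radius $s$ about $0$ in $\fa$.

\begin{lemma}\label{l:fine}
Let $\Gamma\subset G$ be a Zariski dense subsemigroup and let $R_0\ge1$. There are $C,c>0$ such that, for every large $n$, some $\zeta_n\in Z$ with $d(\zeta_n,e)\le Cn$ has the following property. Every point of $\zeta_nM^\circ\exp B(R_0)$ is within $e^{-cn}$ of $z(h)$ for some $e^{Cn}$-bounded $h\in\Gamma$.
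\end{lemma}

\begin{proof}
By \cite{Be1}, $\Gamma$ carries a finitely supported admissible measure $\mu$. Let $\nu_n$ be the law of $z(S_n)$ weighted by $\vartheta_R(S_n)$. By Lemma \ref{l:bruhat}, we may fix $R$ so that $\nu_n(Z)\ge1/2$ for large $n$. By \eqref{e:bdd}, every atom of $\nu_n$ is $z(h)$ for an $e^{Cn}$-bounded $h\in\Gamma$, and lies within $Cn$ of $e$.

Choose $\varepsilon\le1/(4R_0+4)$ so small that every $\rho$ with $|\rho|\le\varepsilon$ is trivial on $M^\circ$. Take a real Schwartz function $\Psi_0$ on $\fa$ whose Fourier transform equals $1$ for $\|\psi\|\le\varepsilon$ and $0$ for $\|\psi\|\ge2\varepsilon$. Give $M^\circ$ mass one, and put
\[
\Psi(me^v)=\mathbf 1_{M^\circ}(m)\Psi_0(v),\qquad p_n=\nu_n*\Psi.
\]
Let $\zeta_n$ be a point where $|p_n|$ attains its maximum $s_n$. We have $\int p_n\ge1/2$, while the integral of $|p_n|$ outside the ball of radius $2Cn$ tends to zero. Hence $s_n\ge cn^{-r}$. The function $p_n$ is $M^\circ$-invariant, and by Bernstein's inequality it is $2\varepsilon s_n$-Lipschitz along $A$. So on $\zeta_nM^\circ\exp B(R_0+1)$ it has constant sign and modulus at least $s_n/2$.

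Let $\varphi_\delta\ge0$ be a standard smooth bump of integral one supported in the $\delta$-ball of $Z$. The Fourier transform of $(\nu_n-p_n)*\varphi_\delta$ vanishes for $|\rho|\le\varepsilon$. Elsewhere, by \eqref{e:fourier}, its norm is at most $C(1+|\rho|)^2e^{-cn}\|\hat\varphi_\delta(\rho)\|$. Since dimensions and Plancherel measure grow polynomially in $|\rho|$, Fourier inversion on $M\times A$ gives
\[
\|\nu_n*\varphi_\delta-p_n*\varphi_\delta\|_\infty\le C\delta^{-C}e^{-cn}.
\]
For $\delta=e^{-c'n}$ with $c'$ small and $n$ large, this is less than $s_n/2$. Hence $\nu_n*\varphi_\delta$ vanishes nowhere on $\zeta_nM^\circ\exp B(R_0)$. Every point of that set, including $\zeta_n$, is therefore within $\delta$ of an atom of $\nu_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dense}]
We approach $v$ to within a bounded distance by powers of fixed elements, and correct the error by Lemma \ref{l:fine}.

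The cone $\mathcal L_\Gamma$ is also the closed cone spanned by the Jordan projections of the loxodromic elements of $\Gamma$ \cite{Be1}. So we can choose loxodromic $\gamma_1,\dots,\gamma_s\in\Gamma$, with $\gamma_s=\gamma_1$, such that $\mathcal C\setminus\{0\}$ lies in the interior of $\sum_j\R_{\ge0}\lambda(\gamma_j)$ and the $m(\gamma_j)$ generate $M_\Gamma/M^\circ$. By compactness there is $\beta>0$ such that, if $v\in\mathcal C$ and $\|v'-v\|\le\beta\|v\|$, then
\begin{equation}\label{e:cone}
v'=\sum_jt_j\lambda(\gamma_j)\qquad\text{for some }t_j\ge\beta\|v\|.
\end{equation}
Write $\gamma_j=u_jb_ju_j^{-1}$ with $b_j=\hat\lambda(\gamma_j)$. After conjugating $\Gamma$, we may take $u_1=u_s=e$. By Zariski density, there are $f_1,\dots,f_{s-1}\in\Gamma$ such that $h_j=u_j^{-1}f_ju_{j+1}$ lies in the open cell. For $\mathbf n=(n_1,\dots,n_s)$ put
\[
w(\mathbf n)=b_1^{n_1}z(h_1)b_2^{n_2}\cdots z(h_{s-1})b_s^{n_s}\in Z.
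\]
Choose $R_0$ so that the $\fa$-component of $w(\mathbf n)$ is within $R_0$ of $\sum_jt_j\lambda(\gamma_j)$ whenever
\begin{equation}\label{e:round}
|n_j-t_j|\le\#(M/M^\circ)\qquad\text{for all }j.
\end{equation}

Let $v\in\mathcal C$ be large. Apply Lemma \ref{l:fine} with this $R_0$ and $n=\lfloor\varepsilon\|v\|\rfloor$, where $\varepsilon>0$ is a small constant. Let $v'$ be $v$ minus the $\fa$-component of $\zeta_n$. For small $\varepsilon$ we can write $v'$ as in \eqref{e:cone}. For $\mathbf n$ satisfying \eqref{e:round} and an $e^{Cn}$-bounded $h\in\Gamma$, consider
\[
\gamma=h\gamma_1^{n_1}f_1\gamma_2^{n_2}\cdots f_{s-1}\gamma_s^{n_s}=h\,b_1^{n_1}h_1b_2^{n_2}\cdots h_{s-1}b_s^{n_s}\in\Gamma.
\]
Each $b_j^{n_j}$ is $e^{-c_2\|v\|}$-contracting, with $c_2>0$ independent of $\varepsilon$. If $\varepsilon$ is small, Lemma \ref{l:product} shows that $\gamma$ is loxodromic and
\begin{equation}\label{e:final}
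d\bigl(\hat\lambda(\gamma),z(h)w(\mathbf n)\bigr)\le e^{-c_2\|v\|/2}.
\end{equation}

Taking $z(h)$ close to $\zeta_n$ shows that $\zeta_nw(\mathbf n)$ lies in the open subgroup $M_\Gamma A$. Increasing $n_j$ by one multiplies its class in the abelian group $M_\Gamma/M^\circ$ by that of $m(\gamma_j)$. Given $m\in M_\Gamma$, we may thus choose $\mathbf n$ satisfying \eqref{e:round} with $\zeta_nw(\mathbf n)\in mM^\circ A$. Then
\[
me^v\,w(\mathbf n)^{-1}\in\zeta_nM^\circ\exp B(R_0).
\]
By Lemma \ref{l:fine}, we can choose $h$ with $d(z(h)w(\mathbf n),me^v)\le e^{-cn}$. Together with \eqref{e:final}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:llt}]
Let $q=\lfloor\varepsilon_1n\rfloor$ and $R=e^{\varepsilon_2q}$, where $\varepsilon_1,\varepsilon_2\in(0,1/2)$ are small constants. Write $S_n=wS_q$ and $w=ke^{\kappa(w)}l$ with $k,l\in K$. Then $w$ is independent of $S_q$, and $S_n$ is conjugate to $(lS_qk)e^{\kappa(w)}$.

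By Proposition \ref{p:facts}(1), Lemma \ref{l:bruhat} and \eqref{e:bdd}, the following hold outside an event of exponentially small probability: $\vartheta_R(lS_qk)=1$, the element $lS_qk$ is $e^{Cq}$-bounded, and $e^{\kappa(w)}$ is $e^{-cn}$-contracting. Here $C$ and $c$ do not depend on $\varepsilon_1,\varepsilon_2$. For small $\varepsilon_1$, Lemma \ref{l:product} then shows that $S_n$ is loxodromic and that $\hat\lambda(S_n)$ is exponentially close to $z(lS_qk)e^{\kappa(w)}$. The normalized character of $\rho$ is $C(1+|\rho|)$-Lipschitz. Conditioning on $w$ and applying \eqref{e:fourier} at time $q$, with $\varepsilon_2$ small, proves (1).

For (2), let $\Phi_n(\psi)=\E e^{\ii\psi(\lambda(S_n)-n\lambda_\mu)}$. Fix $\varepsilon\leq 1$ so that Proposition \ref{p:facts}(4) applies for $\|\psi\|\le\varepsilon$. For such $\psi$ and $\rho=e^{\ii\psi}$, use Lemma \ref{l:LY} for the first $\lfloor q/2\rfloor$ steps and Proposition \ref{p:facts}(4) for the remaining ones. This bounds the left side of \eqref{e:fourier} at time $q$ by $C(1+R^C\theta^{q/2})e^{-cq\|\psi\|^2}$. The preceding argument and (1) now give
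\[
|\Phi_n(\psi)|\le\begin{cases}Ce^{-cn\|\psi\|^2},&\|\psi\|\le\varepsilon,\\ C(1+\|\psi\|)^2e^{-cn},&\|\psi\|\ge\varepsilon.\end{cases}
\]
By Fourier inversion, the left side of (2) equals
\[
\frac{n^{r/2}}{(2\pi)^r}\int_{\fa^*}\hat\varphi(\delta\psi)\,e^{-\ii\psi(v-n\lambda_\mu)}\,\Phi_n(\psi)\,d\psi.
\]
The region $\|\psi\|\ge\varepsilon$ contributes $O_\varphi(n^{r/2}\delta^{-r-2}e^{-cn})$. This tends to zero uniformly for $\delta\in[e^{-c'n},1]$ if $c'<c/(r+2)$. In the remaining region, substitute $\psi=\psi'/\sqrt n$. By Proposition \ref{p:facts}(4) and dominated convergence, the function $\hat\varphi(\delta\psi'/\sqrt n)\Phi_n(\psi'/\sqrt n)\mathbf 1_{\|\psi'\|\le\varepsilon\sqrt n}$ converges in $L^1$, uniformly in $\delta\le1$, to $\int\varphi$ times the characteristic function of $p_\mu$. This proves (2), uniformly in $v$.
\end{proof}

\end{document}
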